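\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Stretched Exponential Return Probabilities on $SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $SL_3(\Z)$ carries irreducible, symmetric, finitely supported random walks which obey no local limit theorem of the form $p_n\sim C\rho^n n^{-a}$. For every $\theta<1/3$ there is an open set of such walks for which $\rho^{-n}p_n$ lies between $\exp(-Cn^{1/3})$ and $C\exp(-n^{\theta})$.

The walks are trapped by the cosets of the non-amenable subgroup $\Z^2\rtimes GL_2(\Z)$. The proof uses a bound on Green functions of $GL_2(\Z)$ which holds up to the spectral radius and survives perturbations of infinite range.
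\end{abstract}

\maketitle

\section{Introduction}

The local limit problem is one of the oldest questions about random walks on groups (see \cite{woess}). Given a symmetric probability measure $\mu$ on a group $\Gamma$, it asks for the behavior of the return probabilities $p_n=\mu^{*n}(e)$. Their exponential rate is the norm $\rho$ of $\mu$ on $\ell^2(\Gamma)$, so the problem concerns the correction $\rho^{-n}p_n$.

For walks with a density on a semisimple Lie group the correction is a power of $n$, by a theorem of Bougerol \cite{bougerol}. On $SL_3(\R)$ it is $n^{-4}$. Cocompact lattices of $SL_2(\R)$ inherit the power of the ambient group, and so does $SL_2(\Z)$ (see \cite{gl}). It is natural to ask whether on $SL_3(\Z)$ the correction is at least bounded below by some power of $n$, for every finitely supported symmetric measure whose support generates the group. In this work we show that it is not.

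Let $\Gamma=SL_3(\Z)$, and consider the parabolic subgroup
\[
P=\left\{\begin{pmatrix} g & a\\ 0&\det g\end{pmatrix}:\ g\in GL_2(\Z),\ a\in\Z^2\right\}.
\]
The elements with $g=1$ are called \emph{translations} and are denoted $t_a$. They form a normal subgroup $U$ of $P$, with quotient $M=GL_2(\Z)$.

\begin{defn}
A \emph{base measure} is a symmetric probability measure $A$ on $P$ whose support is finite, generates $P$, and contains $e$ and the four translations $t_{(\pm1,\pm1)}$.
\end{defn}

Our main result describes all the walks near a base measure.

\begin{thm}\label{thm:main}
Let $A$ be a base measure, let $S\subset\Gamma$ be a finite symmetric set containing its support, and let $0<\theta<1/3$. For every symmetric probability measure $\mu$ on $S$ which is close enough to $A$ there is a constant $C$ such that, for all $n\ge1$,
\[
\exp(-Cn^{1/3})\le\rho^{-n}\mu^{*n}(e)\le C\exp(-n^{\theta}).
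\]
\end{thm}

The set $S$ may generate $\Gamma$. For example, one may take $\mu=(1-\epsilon)A+\epsilon\nu$, where $\nu$ is uniform on the twelve elementary matrices $1\pm E_{ij}$ and $\epsilon>0$ is small. We therefore get:

\begin{cor}
Assume that $S$ generates $SL_3(\Z)$. Among the symmetric probability measures with support $S$ there is a non-empty open set on which $n^a\rho^{-n}p_n\to0$ for every $a$. For these measures, all the derivatives of the Green function $\sum p_nz^n$ are finite at its radius of convergence.
\end{cor}

The proof depends on the following estimate on $M$, which may be of independent interest. For an invertible matrix write $|g|=\log\max(\|g\|,\|g^{-1}\|)$, using the Euclidean operator norm, and let $d(x,y)=|xy^{-1}|$. For a function $f$ on a matrix group write $f^{(\alpha)}(g)=(1+|g|)^\alpha f(g)$, and let $\|f\|$ be the norm of left convolution by $f$ on $\ell^2$.

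\begin{thm}\label{thm:levi}
Let $\bar A$ be a symmetric probability measure on $M$ whose support is finite and generates $M$. There are $0<\epsilon_0\le1$ and $C$ with the following property. Let $\sigma\ge0$ be a symmetric function on $M$ with $\|\sigma^{(4)}\|\le\epsilon_0$, and let $\|\bar A+\sigma\|<\lambda\le3$. Then for every $k\ge1$ and every $Z\subset M$ of $d$-diameter at most $k$,
\[
\|1_Z(\lambda-\bar A-\sigma)^{-1}1_Z\|\le Ck^2 .
\]
\end{thm}

Here $d$ is not a word metric. Because of the unipotent elements, the word diameter of $Z$ may be exponential in $k$.

\subsection*{Related Works}

On non-elementary hyperbolic groups the correction is $n^{-3/2}$ for all irreducible aperiodic symmetric walks of finite range. This is due to Gou\"ezel and Lalley \cite{gl} for cocompact Fuchsian groups and to Gou\"ezel \cite{gouezel} in general. On any group with the rapid decay property the correction is bounded below by a power of $n$, as observed by Chatterji, Pittet and Saloff-Coste \cite{cps}. The group $SL_3(\Z)$ does not have this property, since it contains a solvable subgroup of exponential growth (see \cite{chatterji}). This fact alone gives no information on measures which generate the whole group.

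Cartwright \cite{cartwright} discovered that a walk on a free product can take its local limit exponent from one of the factors. The phenomenon was studied further in \cite{cg}, and for relatively hyperbolic groups in \cite{dussaule,dpt}, where it is called spectral degeneracy. Theorem \ref{thm:main} is a result of this kind, and we follow these works in using the kernel of first return to a subgroup. They rely on the tree-like arrangement of the cosets, which is not available in $SL_3(\Z)$.

Varopoulos \cite{varopoulos} showed that connected Lie groups fall into two classes, with corrections of polynomial type and of type $\exp(-n^{1/3})$ respectively. Semisimple groups belong to the first class, and our theorem shows that their lattices need not follow them. In a different direction, Bodart \cite{bodart} found a generating multiset of $SL_3(\Z)$ whose Green series is not D-finite.

\subsection*{Method and Scope of the Work}

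A walk which stays for a long time near one coset of $P$ must travel far in $M$, by Theorem \ref{thm:levi}. On its way it collects translations of many different magnitudes, so it becomes spread over a very large part of a coset of $U$. This has two effects. The walk is unlikely to return to its starting point. In addition, a certain height function is, with high probability, smaller on the current coset than on all the cosets nearby. Two nearby cosets cannot both be lowest, and this makes passages from one long stay to another rare.

The first return kernel is not known in advance, so we bound it by a continuity argument in the spectral parameter. This device is familiar from the lace expansion (see \cite{hs}).

The result has two limitations. We do not determine the exact order of $\log(\rho^{-n}p_n)$, as the neighborhood of $A$ given by the proof shrinks when $\theta\to1/3$. We also use that $M$ acts on a tree, and do not treat $SL_d(\Z)$ for $d\ge4$.

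\subsection*{Structure of the Work}

Part 1 fixes notation, proves the lower bound of Theorem \ref{thm:main}, and proves Theorem \ref{thm:levi}. Part 2 studies the stay of the walk near a single coset of $P$. Part 3 joins the stays together and proves the upper bound.

\part{Green Functions}

\section{Non-Negative Kernels}\label{sec:kernels}

We identify a function $f$ on a group with the kernel $f(x,y)=f(xy^{-1})$ and with the corresponding operator. Such kernels are called \emph{invariant}. Inequalities between kernels are always entrywise, and $\|f\|_2$ is the $\ell^2$-norm of the function $f$. Indicator functions and weights act by multiplication. The letters $c,C$ denote positive constants which may change from line to line.

The norm of a non-negative kernel is monotone in its entries and is continuous under increasing limits. If the kernel is also symmetric, its norm is the top of its spectrum. For $h\in P$ let $\bar h$ be its image in $M$, and for a function $f$ on $P$ let $\bar f$ be its push-forward. Since $U$ is amenable, the theorem of Kesten \cite{kesten} gives
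\begin{equation}\label{eq:kesten}
\|f\|=\|\bar f\|\qquad\text{for every } f\ge0 \text{ on } P .
\end{equation}

The pseudo-metric $d$ on $\Gamma$ or on $M$ is comparable to the distance between $x^{-1}o$ and $y^{-1}o$ in the symmetric space of $SL_3(\R)$ or $SL_2(\R)$, where $o$ is the standard base point. Balls of radius $k\ge1$ have at most $e^{Ck}$ elements. We need the following result of Lang and Schlichenmaier.

\begin{thm}[\cite{ls}, section 3]
A homogeneous Hadamard manifold has finite Nagata dimension. That is, there is a constant $C$ such that for every $k>0$ the manifold has a cover by sets of diameter at most $Ck$, with every set of diameter at most $k$ meeting at most $C$ of them.
\end{thm}

\begin{cor}\label{cor:cover}
For every $k\ge1$, each of the groups $\Gamma$ and $M$ has a cover $(Z_i)$ by sets of diameter at most $Ck$ such that:
\begin{enumerate}
\item Every point lies in at most $C$ of the sets, and every set of diameter at most $k$ is contained in one of them.
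\item There are functions $\chi_i\ge0$ supported on $Z_i$, with $\sum\chi_i^2=1$ and $\sum_i|\chi_i(x)-\chi_i(y)|^2\le Cd(x,y)^2/k^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Take a cover $(Z_i')$ such that a set of diameter $2k$ meets at most $C$ members. Let $Z_i$ be the closed $k$-neighborhood of $Z'_i$, put $f_i=\max(0,1-d(\cdot,Z_i')/k)$, and let $\chi_i=f_i/(\sum_jf_j^2)^{1/2}$.
\end{proof}

The lower bound of Theorem \ref{thm:main} follows by the usual localization argument.

\begin{prop}\label{prop:lower}
If $\mu$ is a finitely supported symmetric probability measure on $\Gamma$ and $\mu(e)>0$, then $p_n\ge\rho^n\exp(-Cn^{1/3})$.
\end{prop}

\begin{proof}
On the support of the kernel $\mu$ we have $\sum_i\chi_i(x)\chi_i(y)\ge1-C/k^2$. Hence for $\xi\ge0$,
\[
\sum_i\langle\mu\chi_i\xi,\chi_i\xi\rangle\ge(1-C/k^2)\langle\mu\xi,\xi\rangle,\qquad\sum_i\|\chi_i\xi\|^2=\|\xi\|^2 .
\]
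So some $Z=Z_i$ satisfies $\|1_Z\mu1_Z\|\ge\rho(1-C/k^2)$, with a larger $C$. For large $k$ we get
\[
e^{Ck}p_{2n}\ge\operatorname{tr}(1_Z\mu1_Z)^{2n}\ge\rho^{2n}(1-C/k^2)^{2n}.
\]
Take $k=n^{1/3}$, and use $p_{n+1}\ge\mu(e)p_n$ for odd times and for small $n$.
\end{proof}

\section{The Green Function on $GL_2(\Z)$}\label{sec:levi}

This section proves Theorem \ref{thm:levi}. Constants depend only on $\bar A$. We assume $\|\sigma^{(4)}\|\le\epsilon_0\le1$, and in this section only we write
\[
G=(\lambda-\bar A-\sigma)^{-1}=\sum_{n\ge0}\lambda^{-n-1}(\bar A+\sigma)^n .
\]
Thus $G(x,y)$ is a sum over paths, in which each step is labeled as an $\bar A$-step or a $\sigma$-step. Notice that $\|\bar A\|<\lambda\le3$.

\subsection*{The Farey Tree}

The group $M$ acts on the trivalent tree dual to the Farey tessellation, transitively on the vertices and with finite stabilizers. The triangles around one cusp form a bi-infinite geodesic of the tree, which we call a \emph{line}. Two consecutive edges lie on a unique line, and three lines pass through each vertex. The group permutes the lines transitively, and each line is shifted by one edge by a conjugate of $T_+$, where
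\[
T_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad T_-=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]

\begin{defn}
For vertices $v,v'$, let $s(v,v')-1$ be the number of lines which contain two consecutive edges of the geodesic $[v,v']$.
\end{defn}

The function $s$ satisfies the triangle inequality, does not increase when we pass to a subsegment, and is at most $2$ on pairs lying on one line. Fix a vertex $o$. We regard $x\in M$ as lying over the vertex $x^{-1}o$, and write $s(x,y)$ and $[x,y]$ accordingly. Let $S_k(z)=\{x\in M:s(x,z)\le k\}$.

We recall the connection with continued fractions (see \cite{series}). The matrices $T_\pm$ freely generate the monoid of non-negative matrices of $SL_2(\Z)$. Every element of $M$ is brought into this monoid by multiplying on both sides by signed permutation matrices. The letters of a word $x$ in $T_\pm$ record the left and right turns of a geodesic. So $s(x,e)$ is the number of maximal runs of equal letters in $x$, up to a bounded error. The norm of $x$ is at least exponential in this number, and hence
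\begin{equation}\label{eq:sd}
s(x,y)\le C(1+d(x,y)).
\end{equation}

\subsection*{Sums of Squares}

Put $\phi=G/G(e)$. Adding a step to a path, or cutting a path at its first visit to a point, gives the standard inequalities
\begin{equation}\label{eq:harnack}
G(ax)\ge cG(x),\quad G(xa)\ge cG(x)\quad(a\in\operatorname{supp}\bar A),\qquad\phi(xy)\ge\phi(x)\phi(y).
\end{equation}
In particular, up to a constant factor $G(x,y)$ depends only on the vertices under $x$ and $y$, and we allow vertices as its arguments.

The second bound below is proved by the supermultiplicativity argument of \cite{gouezel}.

\begin{lem}\label{lem:squares}
We have $G(e)\le C$, and $\sum_{x\in S_k(e)}G(x)^2\le Ck$ for $k\ge1$.
\end{lem}

\begin{proof}
Write $G(e)=1/(\lambda(1-\beta))$, where $\beta<1$ is the total weight of the first return loops at $e$, with a factor $\lambda^{-1}$ for each step. Let $e\ne a\in\operatorname{supp}\bar A$. The first return loops avoiding $a$ have weight at most $\beta-\bar A(a)^2/\lambda^2$. So the loops avoiding $a$ contribute at most $C$ to $G(e)$. The loops visiting $a$ contribute $\phi(a)^2G(e)$. Therefore $\phi(a)\ge\phi(a)^2\ge1-C/G(e)$.

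On the other hand, $G$ is a positive operator. With the canonical trace $\tau(f)=f(e)$ we get
\[
\sum_a\bar A(a)\phi(a)=\tau(\bar AG)/\tau(G)\le\|\bar A\|.
\]
Since $M$ is not amenable, $\|\bar A\|<1$, and $G(e)\le C$ follows.

Let $\mathcal W_j$ be the set of words $T_+^{a_1}T_-^{b_1}\cdots T_+^{a_j}T_-^{b_j}$ with positive exponents. Multiplication maps $\mathcal W_j^n$ bijectively onto $\mathcal W_{jn}$, so
\[
\sum_{n\ge1}\Big(\sum_{x\in\mathcal W_j}\phi(x)^2\Big)^n\le\|\phi\|_2^2<\infty .
\]
Hence $\sum_{\mathcal W_j}\phi^2<1$. The set $S_k(e)$ is covered by a fixed finite family of two-sided translates of $\bigcup_{j\le Ck}\mathcal W_j$, and we conclude by \eqref{eq:harnack}.
\end{proof}

\subsection*{Crossing a Line}

Let $w_z(x)=s(x,z)^{-2}$, and define
\[
Y=Y(\lambda)=\sup_{k\ge1}k^{-1/2}\|1_{S_k(z)}Gw_z\| .
\]
By invariance $Y$ does not depend on $z$. For each line $\ell$ choose $z_\ell\in M$ over a vertex of $\ell$. Let $G_\ell$ and $\sigma_\ell$ be the restrictions of the kernels $G$ and $\sigma$ to the pairs $(x,y)$ such that $[x,y]$ meets $\ell$. The next lemma is a substitute, in operator norm, for the inequalities of Ancona used in \cite{gl}.

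\begin{lem}\label{lem:line}
For $k,j\ge1$ we have $\|1_{S_k(z_\ell)}G_\ell1_{S_j(z_\ell)}\|\le C(1+\epsilon_0Y^2)\sqrt{kj}$.
\end{lem}

\begin{proof}
Assume that $[x,y]$ meets $\ell$. Let $p,q$ be the projections of $x,y$ to $\ell$, let $|p-q|$ be their distance in the tree, and let $m$ be a vertex nearest to the midpoint of $[p,q]$.

The paths from $x$ to $y$ which contain a $\sigma$-step whose segment meets $\ell$ have total weight at most $(G\sigma_\ell G)(x,y)$. Consider any other path. The segments of its steps form a walk in the tree which visits $p,m,q$ in this order, and these visits occur during $\bar A$-steps. So the path passes within bounded tree distance of $p,m,q$, in this order. By \eqref{eq:harnack}, such paths have total weight at most $CG(x,p)G(p,m)G(m,q)G(q,y)$. Thus
\[
G_\ell(x,y)\le CG(x,p)\,b(|p-q|)\,G(q,y)+(G\sigma_\ell G)(x,y),\qquad b(n)=G(T_+^{\lfloor n/2\rfloor})^2 .
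\]

Since $s(T_+^n,e)$ is bounded, Lemma \ref{lem:squares} gives $\sum b(n)\le C$. For $p\in\ell$ restrict $G(\cdot,p)$ to the points of $S_k(z_\ell)$ which project to $p$. These functions have disjoint supports, and their $\ell^2$-norms are at most $C\sqrt k$ by the same lemma. So the first term contributes at most $C\sqrt{kj}$ to the norm.

If $[x,y]$ meets $\ell$, then $s(x,z_\ell)$ and $s(y,z_\ell)$ are at most $s(x,y)+2$. By \eqref{eq:sd} we get $\sigma_\ell\le Cw_{z_\ell}\sigma^{(4)}w_{z_\ell}$. So the second term contributes at most $C\epsilon_0Y^2\sqrt{kj}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
Let $k,j\ge1$ be integers. For $x\in M$ let $\mathcal L(x)$ consist of the three lines through $o$, together with the first $j$ lines which contain two consecutive edges of $[e,x]$ (or all such lines, if there are fewer).

Let $x\in S_k(e)$ and $y\in S_j(e)$, and let $v$ be the median of $e,x,y$ in the tree. Some line of $\mathcal L(x)\cap\mathcal L(y)$ passes through $v$, and so meets $[x,y]$. Indeed, if $[o,v]$ has at least two edges we take the line containing the last two, and otherwise we take a line through $o$. Moreover, $\ell\in\mathcal L(x)$ implies $s(x,z_\ell)\le s(x,e)+2$.

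Each $\mathcal L(x)$ has at most $j+3$ members. Summing Lemma \ref{lem:line} over the lines and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:kj}
\|1_{S_k(e)}G1_{S_j(e)}\|\le C(1+\epsilon_0Y^2)\,k^{1/2}j^{3/2}.
\end{equation}
Now $w_e\le4\sum_jj^{-2}1_{S_j(e)}$, where $j$ runs over the powers of $2$. Hence $Y\le C_1(1+\epsilon_0Y^2)$ for some $C_1\ge1$ which does not depend on $\epsilon_0$.

Choose $\epsilon_0<1/(4C_1^2)$. Then $Y$ never takes the value $2C_1$. For fixed $\sigma$, the function $Y(\lambda)$ is continuous on $(\|\bar A+\sigma\|,3]$, and $Y(3)\le1$. Therefore $Y<2C_1$ on the whole interval. By \eqref{eq:sd}, a set of diameter at most $k$ lies in $S_{Ck}(z)$ for any of its points $z$, and the theorem follows from \eqref{eq:kj}.
\end{proof}

\part{A Single Coset}

\section{The First Return Kernel}\label{sec:return}

Fix $A$ and $S$ as in Theorem \ref{thm:main}, and a number $\alpha\ge10$. From now on constants depend only on $A,S,\alpha$. Let $\nu$ be a symmetric probability measure on $S$, let $0<\epsilon\le1$, and put
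\[
F=A+\epsilon\nu,\qquad G=(\lambda-F)^{-1}=\sum_{n\ge0}\lambda^{-n-1}F^n,\qquad\|F\|<\lambda\le3 .
\]
Let $g$ be the restriction of the function $G$ to $P$.

\begin{defn}
An \emph{excursion} is a path of $n\ge2$ steps $\gamma_1,\dots,\gamma_n$ from $e$ to a point of $P$, whose intermediate points lie outside $P$. Its weight is $\lambda^{1-n}\prod F(\gamma_i)$. For $h\in P$ let $\sigma(h)$ be the sum of $\epsilon\nu(h)$ and the weights of the excursions ending at $h$. We put
\[
B=A+\sigma,\qquad m(\lambda)=\|\sigma^{(\alpha)}\| .
\]
\end{defn}

\begin{lem}\label{lem:return}
The kernel $B$ is symmetric, $\|B\|<\lambda$, and $g=(\lambda-B)^{-1}$. The function $m$ is finite and continuous on $(\|F\|,3]$, and $m(3)\le C\epsilon$.
\end{lem}

\begin{proof}
The first and last steps of an excursion come from $\epsilon\nu$. So the excursions of $n$ steps contribute to $\sigma^{(\alpha)}$ a kernel of norm at most $C\epsilon^2n^\alpha\lambda^{1-n}\|F\|^{n-2}$. Since $\|F\|\le2$, the claims on $m$ follow. Symmetry follows by reversing paths.

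Cutting a path at its visits to $P$ gives $g=\sum\lambda^{-k-1}B^k$. The partial sums have norm at most $\|G\|$. As $\|B\|$ belongs to the spectrum of $B$, this forces $\|B\|<\lambda$.
\end{proof}

Let $\epsilon_0$ be given by Theorem \ref{thm:levi} for $\bar A$. Until the end of section \ref{sec:chains} we consider a value of $\lambda$ such that
\begin{equation}\label{eq:boot}
m(\lambda)\le\epsilon_0 .
\end{equation}
We will see in section \ref{sec:end} that for small $\epsilon$ this holds for all $\lambda$.

Let $\Upsilon$ be the uniform probability measure on the four translations $t_{(\pm1,\pm1)}$, and fix $c_0>0$ with $A\ge c_0\Upsilon$. We separate these steps from the others by defining
\[
D=c_0(\lambda-B+c_0\Upsilon)^{-1}.
\]

\begin{lem}\label{lem:D}
The kernel $D$ is symmetric and non-negative, $\|D^{(\alpha)}\|\le C$, and
\begin{equation}\label{eq:gD}
g=c_0^{-1}\sum_{n\ge0}D(\Upsilon D)^n .
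\end{equation}
If $Z\subset M$ has diameter at most $k$, where $k\ge1$, then $\|1_Z\bar D1_Z\|\le e^{-c/k^2}$.
\end{lem}

\begin{proof}
Put $B'=B-c_0\Upsilon\ge0$. By \eqref{eq:kesten}, $\|B'\|=\|\bar B-c_0\|=\|B\|-c_0<\lambda-c_0$. So $D=c_0\sum\lambda^{-n-1}B'^n\ge0$. By subadditivity of $|\cdot|$ and convexity, $\|(B'^n)^{(\alpha)}\|\le n^\alpha\|B'^{(\alpha)}\|\,\|B'\|^{n-1}$, which gives the bound on $D^{(\alpha)}$. Equation \eqref{eq:gD} is obtained by cutting the paths at the steps taken from $c_0\Upsilon$.

Its projection to $M$ reads $\sum_{n\ge1}\bar D^n=c_0(\lambda-\bar B)^{-1}$. Since $|\bar h|\le|h|$, Theorem \ref{thm:levi} applies to $\bar\sigma$. So $\delta=\|1_Z\bar D1_Z\|$ satisfies $\sum_{n\ge1}\delta^n\le Ck^2$.
\end{proof}

\section{Heights and Spread Measures}\label{sec:heights}

Fix a vector $v\in\R^3$ whose coordinates are linearly independent over $\mathbb Q$, and let $\eta$ be the last coordinate function on $\R^3$.

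\begin{defn}
The \emph{height} of $x\in\Gamma$ is $\hgt(x)=|\eta(xv)|>0$. It depends only on the coset $Px$. The \emph{radius} of $x$ is
\[
R(x)=1+\inf\{|\gamma|:\ \gamma\in\Gamma\setminus P,\ \hgt(\gamma x)\le\hgt(x)\}.
\]
For $r\ge1$ we define the weight $W_r(x)=(1+r/R(x))^\alpha$.
\end{defn}

Of two heights one is at most the other, so
\begin{equation}\label{eq:sep}
\min(R(x),R(y))\le1+d(x,y)\qquad\text{whenever }Px\ne Py .
\end{equation}

\begin{defn}
Let $r\ge1$ be an integer. A finite family $(b_j)$ in $\Z^2$ is \emph{$r$-lacunary} if for every non-zero integral row vector $\psi$ one can choose and order $r-1$ of the numbers $|\psi b_j|$ so that they are non-zero and each is at least three times the previous one.

A probability measure on $P$ is \emph{$r$-spread} if it is the law of $t_ah_0$, where $h_0\in P$ is fixed and $a=\sum\pm b_j$, with $(b_j)$ an $r$-lacunary family and independent uniform signs.
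\end{defn}

Since $ht_ah^{-1}=t_{\pm\bar ha}$, the image of an $r$-spread measure under inversion is $r$-spread.

\begin{lem}\label{lem:spread}
If $\kappa$ is $r$-spread then $\max\kappa\le2^{1-r}$ and $\|W_r\kappa W_r\|\le C$.
\end{lem}

\begin{proof}
Let $h=t_ah_0$ have law $\kappa$, and let $\psi\ne0$ be an integral row vector. Condition on all the signs except those of the $r-1$ chosen terms. Then $\psi a$ takes $2^{r-1}$ distinct values, which differ by at least $2$. This proves the first claim. It also shows that $\psi a$ lies in a given interval of length $2$ with probability at most $2^{2-r}$.

Fix $y\in\Gamma$ and $\gamma\notin P$. Let $\psi\ne0$ consist of the first two entries of the last row of $\gamma$, and put $w=h_0yv$. Then
\[
\eta(hyv)=\eta(w),\qquad\eta(\gamma hyv)=\eta(\gamma w)+\eta(w)\,\psi a .
\]
So the event $\hgt(\gamma hy)\le\hgt(hy)$ confines $\psi a$ to an interval of length $2$. Summing over $\gamma$ gives $\mathbb P(R(hy)\le t)\le e^{Ct}2^{2-r}$ for $t\ge1$. Hence $R(hy)>cr$ outside an event of probability at most $Ce^{-cr}$. As $W_r\le(1+r)^\alpha$, we get $\mathbb E\,W_r(hy)^2\le C$. The same holds with $h^{-1}$ in place of $h$. Finally, for $\xi,\zeta\ge0$,
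\begin{align*}
\langle W_r\kappa W_r\xi,\zeta\rangle^2&\le\Big(\sum_{x,y}\kappa(x,y)W_r(x)^2\xi(y)^2\Big)\Big(\sum_{x,y}\kappa(x,y)W_r(y)^2\zeta(x)^2\Big)\\
&\le C\|\xi\|^2\|\zeta\|^2 .\qedhere
\end{align*}
\end{proof}

\begin{cor}\label{cor:mix}
Let $f$ be a countable sum of non-negative multiples of $r$-spread measures. Then $\|W_rfW_r\|\le C\|\bar f\|$ and $\|f\|_2\le C2^{-r/2}\|\bar f\|$.
\end{cor}

\begin{proof}
Decompose $\ell^2(\Gamma)$ into the spaces $\ell^2(Ux)$, which are permuted freely by $M$. A spread measure is supported on one coset of $U$. By the lemma, the block of $W_rfW_r$ from $\ell^2(Ux)$ to $\ell^2(Uhx)$ has norm at most $C\bar f(\bar h)$, and the first claim follows. For the second, $f(h)\le2^{1-r}\bar f(\bar h)$ gives $\|f\|_2^2\le2^{1-r}\|\bar f\|_2^2\le2^{1-r}\|\bar f\|^2$.
\end{proof}

\section{Sojourns}\label{sec:sojourns}

We now write $g$ as a sum of spread measures.

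\begin{defn}
A \emph{sojourn} is a sequence $\omega=(d_0,\dots,d_n)$ in $P$, $n\ge0$. Its weight is $\operatorname{wt}(\omega)=c_0^{-1}\prod D(d_i)$, and its \emph{displacement measure} is the convolution
\[
\kappa_\omega=\delta_{d_n}\Upsilon\delta_{d_{n-1}}\cdots\Upsilon\delta_{d_0}.
\]
The \emph{size} of the step $d_i$ is $1+|d_i|$, and $J(\omega)$ is the largest size of a step.
\end{defn}

Put $u_j=\bar d_n\cdots\bar d_j$ and $u_{n+1}=1$. Moving the translations to the left, we see that $\kappa_\omega$ is the law of $t_ad_n\cdots d_0$, where $a$ is a sum with independent signs of the $2n$ columns of $u_1,\dots,u_n$.

\begin{defn}
The \emph{scale} $r(\omega)$ is the largest $r\in\{1,2,4,\dots\}$ for which this family of columns is $r$-lacunary. We put $g_r=\sum_{r(\omega)=r}\operatorname{wt}(\omega)\kappa_\omega$.
\end{defn}

By \eqref{eq:gD}, $g=\sum_rg_r$. Here and below sums over $r$ run over the powers of $2$.

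Define the \emph{diameter} of a sequence of steps as the maximum of $|\bar d_j\cdots\bar d_i|$ over its intervals, and as $0$ if the sequence is empty. The next lemma says that a sojourn of small scale does not travel far in $M$. Geometrically, it expresses the exponential distortion of horocycles.

\begin{lem}\label{lem:diam}
In a sojourn of scale $r$, a block of $N$ consecutive steps of size at most $J$ has diameter at most $C_0(rJ+\log(N+1))$, where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
Choose $\psi$ for which the condition of being $2r$-lacunary fails. One of the two entries of $\psi u_j$ has absolute value between $\|\psi u_j\|/\sqrt2$ and $\|\psi u_j\|$. Hence the numbers $\log\|\psi u_j\|$, $1\le j\le n$, do not include $2r$ numbers at mutual distances at least $3$. Along the block, consecutive numbers differ by at most $J$. So for the $N+1$ matrices $u_j$ belonging to the block, including its two ends, they lie in an interval of length $w=10rJ$.

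Multiplying all the $u_j$ on the left by one element of $SL_2(\R)$, we may assume that $\psi=(0,1)$ and that $y_j=\|\psi u_j\|\in[1,e^w]$. Write
\[
u_j=\begin{pmatrix}1&x_j\\0&1\end{pmatrix}\begin{pmatrix}y_j^{-1}&0\\0&y_j\end{pmatrix}k_j,\qquad k_j\in O(2).
\]
Then
\[
\|u_i^{-1}u_j\|=\left\|\begin{pmatrix}y_i/y_j&y_iy_j(x_j-x_i)\\0&y_j/y_i\end{pmatrix}\right\| .
\]
For consecutive indices this gives $|x_{j+1}-x_j|\le e^J$. For arbitrary indices it then gives $\|u_i^{-1}u_j\|\le e^w+Ne^{2w+J}$.
\end{proof}

Apply the lemma to the whole sojourn. The translation part of $h\in\operatorname{supp}\kappa_\omega$ is a sum of $O(n+1)$ vectors, each of norm at most $e^{J(\omega)}\max\|u_j\|$. So $|h|\le C(r(\omega)J(\omega)+\log(n+2))$. Put $K_0=1+\max_{\gamma\in S}|\gamma|$. We define the \emph{length} of $\omega$ as
\[
L(\omega)=C_2\,r(\omega)J(\omega)\log(n+3),
\]
with $C_2$ so large that
\begin{equation}\label{eq:length}
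L(\omega)\ge r(\omega)+|h|+2K_0\qquad\text{for all }h\in\operatorname{supp}\kappa_\omega .
\end{equation}

The following proposition collects what we need from this part. Put $b=2\alpha/(\alpha-2)$.

\begin{prop}\label{prop:sojourn}
We have $\|W_rg_rW_r\|\le Cr^b$ and $\|g_r\|_2\le Cr^b2^{-r/2}$. In addition, the kernel
\[
\mathcal G=\sum_r\ \sum_{r(\omega)=r}\operatorname{wt}(\omega)\,\frac{L(\omega)^\alpha}{r^{2\alpha}}\;W_r\kappa_\omega W_r
\]
satisfies $\|\mathcal G\|\le C$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:mix} it is enough to estimate projections to $M$.

Consider the part of $\bar D^N$, $N\ge1$, coming from sequences of diameter at most $k$. With the cover of Corollary \ref{cor:cover}, it is bounded by $\sum_i(1_{Z_i}\bar D1_{Z_i})^N$. By Lemma \ref{lem:D}, its norm is at most $Ce^{-cN/k^2}$.

Let $E_k$ be the sum over $N\ge0$ of the parts of $\bar D^N$ coming from sequences of diameter at most $C_0(k+\log(N+1))$. Let $E_k^+$ be the same sum with the additional factor $\log^\alpha(N+3)$. Summing the last bound over $N$ gives, for $k\ge1$,
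\[
\|E_k\|\le Ck^2,\qquad\|E_k^+\|\le Ck^3 .
\]
Let $D_J$ be the projection to $M$ of the restriction of $D$ to steps of size at least $J$, and let $D_*$ be the projection of $D^{(\alpha)}$. Then $\|D_*\|\le C$ and $\|D_J\|\le CJ^{-\alpha}$.

Put $J_0=r^{2/(\alpha-2)}$. By Lemma \ref{lem:diam}, the sojourns of scale $r$ with $J(\omega)<J_0$ contribute at most $E_{rJ_0}$ to $\bar g_r$. Those with $J\le J(\omega)<2J$ contribute at most $c_0^{-1}E_{2rJ}D_JE_{2rJ}$, as we see by marking a largest step; the factor $c_0^{-1}$ is to be included in the first contribution as well. Summing over $J=J_0,2J_0,4J_0,\dots$ we get
\[
\|\bar g_r\|\le Cr^2J_0^2+Cr^4J_0^{4-\alpha}\le Cr^b .
\]
This proves the first two claims.

For the last claim, give each sojourn of scale $r$ the additional factor $(J(\omega)\log(n+3))^\alpha$. The sojourns with one step contribute a kernel of norm at most $C$. In the others, mark a largest step, and then a largest one among the rest. Assume that the second has size in $[J,2J)$, with $J$ a power of $2$. The remaining three blocks have steps of size less than $2J$, and if they have $N_1,N_2,N_3$ steps then $\log(n+3)\le C\prod\log(N_i+3)$. So these sojourns contribute at most
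\[
C\big(E^+D_*E^+D_JE^++E^+D_JE^+D_*E^+\big),\qquad E^+=E^+_{2rJ}.
\]
This has norm at most $C(rJ)^9J^{-\alpha}$, and the sum over $J$ is at most $Cr^9$. Therefore $\|\mathcal G\|\le C\sum_rr^{9-\alpha}\le C$.
\end{proof}

\part{The Whole Group}

\section{Chains of Cosets}\label{sec:chains}

Inequality \eqref{eq:sep} allows only few points of large radius along a path which runs through different cosets. The next lemma makes this precise.

\begin{lem}\label{lem:packing}
Let $q\ge0$, and let $y_0,x_1,y_1,\dots,x_q,y_q\in\Gamma$. Assume that the cosets $Py_0,\dots,Py_q$ are distinct, that $Px_i=Py_i$, and that $x_iy_{i-1}^{-1}\in S$. Let $t\ge1$, $1\le r_i\le t$ and $L_i\ge r_i+d(x_i,y_i)+2K_0$. Put
\[
\Pi=\prod_{i=1}^q\frac{L_i^\alpha}{r_i^{2\alpha}}\,W_{r_i}(x_i)W_{r_i}(y_i).
\]
\begin{enumerate}
\item We have $1\le C^{q+1}W_t(y_0)\,\Pi$.
\item Assume also that $q\ge1$, that $L=\sum L_i\le t$, and that $x_{q+1}\in Py_0$ satisfies $x_{q+1}y_q^{-1}\in S$. Then $L^\alpha\le C^{q+1}W_t(y_0)W_t(x_{q+1})\,\Pi$.
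\end{enumerate}
\end{lem}

\begin{proof}
Define the truncated radii $a_i=\min(R(x_i),r_i)$ and $b_i=\min(R(y_i),r_i)$ for $1\le i\le q$, and $b_0=\min(R(y_0),t)$. Let $a_{q+1}=1$ in case (1), and $a_{q+1}=\min(R(x_{q+1}),t)$ in case (2). For $0\le j\le q$ put $m_j=\max(b_j,a_{j+1})$. By \eqref{eq:sep}, $b_ja_{j+1}\le K_0m_j$.

Let $z\ge1$, and in case (2) assume $z\le L$. We claim that if $j<j'$ and $m_j,m_{j'}>z$, then $\sum_{j<i\le j'}L_i\ge z$. Choose $p\in\{y_j,x_{j+1}\}$ and $p'\in\{y_{j'},x_{j'+1}\}$ whose truncated radii exceed $z$. If they lie in different cosets, the claim follows from \eqref{eq:sep}, since the sum is at least $1+d(p,p')$. Otherwise there are two possibilities. Either $(p,p')=(x_{j'},y_{j'})$, and then $z<r_{j'}\le L_{j'}$. Or we are in case (2) with $(p,p')=(y_0,x_{q+1})$, and then the sum is $L$.

It follows that the number $N(z)$ of indices with $m_j>z$ satisfies
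\[
N(z)\le1+\sum_{i=1}^q\min(1,L_i/z).
\]
Also $N(z)=0$ for $z\ge t$, and in case (2) we have $N(z)\le2$ for $z>L$. Now
\[
\sum_j\log m_j=\int_1^tN(z)\frac{dz}z,\qquad\int_1^\infty\min(1,L_i/z)\frac{dz}z=1+\log L_i .
\]
So $\prod m_j\le t\prod(eL_i)$ in case (1), and $\prod m_j\le(t^2/L)\prod(eL_i)$ in case (2). The same bounds hold for $\prod_jb_ja_{j+1}$, up to the factor $K_0^{q+1}$. We divide by this product, raise to the power $\alpha$, and use $\min(R(x),r)^{-\alpha}\le r^{-\alpha}W_r(x)$.
\end{proof}

To apply the lemma we erase loops at the level of cosets. Let a path start at $x_0$, and let $y_0$ be its last point in $Px_0$. If the path does not end there, its next step comes from $\epsilon\nu$ and leads to a point $x_1$ in a new coset. Let $y_1$ be the last point in $Px_1$, and continue in this way. The cosets $Px_i$ are distinct. The possible pieces of path from $x_i$ to $y_i$ have total weight at most $g(y_ix_i^{-1})$.

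\begin{defn}
A \emph{chain} consists of points $x_0,y_0,\dots,x_q,y_q$ and sojourns $\omega_0,\dots,\omega_q$, such that $Px_i=Py_i$ and these $q+1$ cosets are distinct. Its weight is
\[
\prod_{i=0}^q\operatorname{wt}(\omega_i)\kappa_{\omega_i}(y_ix_i^{-1})\prod_{i=1}^q\epsilon\nu(x_iy_{i-1}^{-1}).
\]
A \emph{half chain} is defined in the same way, with $x_0$, $\omega_0$ and their factor omitted. A \emph{closed chain} is a half chain with $q\ge1$, followed by a step to a point $x_{q+1}\in Py_0$, which carries the factor $\epsilon\nu(x_{q+1}y_q^{-1})$.
\end{defn}

The loop erasure shows that $G$ is bounded by the total weight of the chains with the given endpoints. Applied to the interior of an excursion, it shows that $\sigma-\epsilon\nu|_P$ is bounded by the total weight of the closed chains. By \eqref{eq:length}, Lemma \ref{lem:packing} applies to half chains and closed chains of positive weight, with $r_i=r(\omega_i)$ and $L_i=L(\omega_i)$. When we sum over $\omega_i$ against the corresponding factor of $\Pi$, we get exactly the kernel $\mathcal G$.

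\begin{prop}\label{prop:improve}
If $\epsilon$ is small enough and \eqref{eq:boot} holds, then $m(\lambda)\le C\epsilon$.
\end{prop}

\begin{proof}
For an integer $t\ge1$, let $f_t$ be the invariant kernel obtained by summing over the closed chains with $L=\sum L(\omega_i)\le t$, each weight being multiplied by $L^\alpha$. It is a function on $P$. We apply Lemma \ref{lem:packing}(2) and then drop all the restrictions on the chain. This gives
\[
f_t\le W_t\,\mathcal T\,W_t,\qquad\mathcal T=\sum_{q\ge1}(C\epsilon\,\nu\mathcal G)^q\,C\epsilon\nu .
\]
By Proposition \ref{prop:sojourn}, $\|\mathcal T\|\le C\epsilon^2$ when $\epsilon$ is small.

Let $\kappa$ be the law of the translation by $\sum_{j=1}^t(\pm3^j,\pm3^j)$, with independent signs. It is $t$-spread, and $\bar\kappa=\delta_e$. By \eqref{eq:kesten}, Lemma \ref{lem:spread} and $W_t\ge1$,
\[
\|f_t\|=\|\kappa f_t\kappa\|\le\|\kappa W_t\|\,\|\mathcal T\|\,\|W_t\kappa\|\le C\epsilon^2 .
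\]
The endpoints of a closed chain satisfy $1+d(y_0,x_{q+1})\le L$. Hence $\sigma^{(\alpha)}\le\epsilon\nu^{(\alpha)}+\lim_tf_t$, and the claim follows.
\end{proof}

\begin{prop}\label{prop:K}
If $\epsilon$ is small enough and \eqref{eq:boot} holds, then $G\le\sum_rK_r$ for non-negative invariant kernels $K_r$ with
\[
\|K_r\|\le Cr^b,\qquad\|K_r\|_2\le Ce^{-cr}.
\]
\end{prop}

\begin{proof}
Let $K_r$ be the total weight of the chains in which the largest scale of a sojourn is $r$. Let $Q_r$ be the total weight of the half chains in which all the scales are at most $r$. Both kernels are invariant. Lemma \ref{lem:packing}(1) with $t=r$ gives
\[
Q_r\le\Psi W_r,\qquad\Psi=C\sum_{q\ge0}(C\epsilon\,\mathcal G\nu)^q .
\]
Define $Q_r'$ like $Q_r$, but omitting the last sojourn of a chain instead of the first. Applying the lemma to the points in reverse order gives $Q_r'\le W_r\Psi'$, where $\Psi'=C\sum_{q\ge0}(C\epsilon\,\nu\mathcal G)^q$. For small $\epsilon$ the norms of $\Psi$ and $\Psi'$ are at most $C$.

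By marking a sojourn of scale $r$ we get $K_r\le Q_rg_rQ_r'$. Proposition \ref{prop:sojourn} now gives
\[
\|K_r\|\le\|\Psi\|\,\|W_rg_rW_r\|\,\|\Psi'\|\le Cr^b .
\]
The kernels $Q_r$ and $Q_r'$ are invariant and have norm at most $C(1+r)^\alpha$. Therefore
\[
\|K_r\|_2\le\|Q_r\|\,\|g_r\|_2\,\|Q'_r\|\le Cr^{2\alpha+b}2^{-r/2}.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{sec:end}

The lower bound of Theorem \ref{thm:main} is Proposition \ref{prop:lower}. For the upper bound, choose $\alpha\ge10$ so large that
\[
\frac1{b+1}=\frac{\alpha-2}{3\alpha-2}>\theta .
\]
Fix $\epsilon$ so small that Propositions \ref{prop:improve} and \ref{prop:K} apply, and that the bounds $C\epsilon$ of Lemma \ref{lem:return} and Proposition \ref{prop:improve} are at most $\epsilon_0/2$. This choice depends neither on $\nu$ nor on $\lambda$.

Every symmetric probability measure $\mu$ on $S$ which is close enough to $A$ satisfies $(1+\epsilon)\mu\ge A$. So $(1+\epsilon)\mu=A+\epsilon\nu=F$ for some symmetric probability measure $\nu$ on $S$. Put $\rho_F=\|F\|$, and let $\pi$ be the spectral measure of $F$ at $\delta_e$. Then
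\[
\rho^{-n}\mu^{*n}(e)=\int(x/\rho_F)^n\,d\pi(x).
\]

The function $m$ is continuous on $(\rho_F,3]$ and satisfies $m(3)\le\epsilon_0/2$. By Proposition \ref{prop:improve} it takes no value in $(\epsilon_0/2,\epsilon_0]$. Hence \eqref{eq:boot} holds on the whole interval, and so does Proposition \ref{prop:K}.

Let $\|\cdot\|_{2q}$ be the non-commutative $L^{2q}$-norm defined by the trace $\tau(f)=f(e)$, where $q\ge1$ is an integer. We have
\[
\|K_r\|_{2q}\le\|K_r\|^{1-1/q}\|K_r\|_2^{1/q}\le Cr^be^{-cr/q}.
\]
The sum of the right hand side over the powers of $2$ is at most $Cq^b$. All the kernels are non-negative, so by H\"older's inequality for $\tau$,
\[
\tau(G^{2q})\le\sum_{r_1,\dots,r_{2q}}\tau(K_{r_1}\cdots K_{r_{2q}})\le(Cq^b)^{2q}.
\]
Letting $\lambda$ decrease to $\rho_F$, we obtain
\[
\int(\rho_F-x)^{-2q}\,d\pi(x)\le(Cq^b)^{2q}.
\]

For $0\le x<\rho_F$, the inequality $e^{-t}\le(2q/t)^{2q}$ gives
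\[
(x/\rho_F)^n\le e^{-n(\rho_F-x)/\rho_F}\le\Big(\frac{2q\rho_F}{n(\rho_F-x)}\Big)^{2q}.
\]
The kernel $F-A(e)\delta_e$ is non-negative and has norm $\rho_F-A(e)$. So the spectrum of $F$ lies above $-\rho_F+2A(e)$, and its negative part contributes at most $e^{-cn}$. Altogether, for every $q\ge1$,
\[
\rho^{-n}\mu^{*n}(e)\le\Big(\frac{C_3\,q^{b+1}}n\Big)^{2q}+e^{-cn}.
\]
For large $n$ take $q=\lfloor(n/eC_3)^{1/(b+1)}\rfloor$. The right hand side is then at most $C\exp(-cn^{1/(b+1)})$, which is bounded by a constant multiple of $\exp(-n^\theta)$. \qed

\end{document}
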